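\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\pp}{\partial}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\title{Stable Skyrmions of Every Integer Charge in Two-Component Nonlinear Schr\"odinger Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Skyrmions of integer topological charge in binary Bose--Einstein condensates have been known from simulations since 2001. Lin and Wei pointed out that a proof was missing, and constructed planar half-skyrmions. We prove that the two-component Gross--Pitaevskii system on $\R^3$ has travelling skyrmions of every integer charge. They form sets which are compact up to translation and orbitally stable in the energy space, without any symmetry assumption. The result holds for all miscible repulsive mixtures, with any mass ratio, and for an explicit range of immiscible mixtures which includes $^{87}$Rb. The main step is an energy barrier against the vanishing of the total density, uniform in the momentum, which we obtain from a reflection argument and a Liouville theorem.
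\end{abstract}

\section{Introduction}

A mixture of two Bose--Einstein condensates with repulsive interactions is described, in suitable units, by
\begin{equation}\label{gp}
\begin{cases}
i\pp_t\psi_1=-\kappa\Delta\psi_1+(\gamma|\psi_1|^2+\beta|\psi_2|^2)\psi_1,\\
i\pp_t\psi_2=-\Delta\psi_2+(\beta|\psi_1|^2+|\psi_2|^2)\psi_2,
\end{cases}\qquad x\in\R^3 .
\end{equation}
Here $\kappa>0$ is the ratio of the atomic masses and $\beta,\gamma>0$ are ratios of coupling constants. The mixture is miscible if $\beta^2<\gamma$ and immiscible if $\beta^2>\gamma$. We suppose that only the second species is present at infinity. A continuous field $\Psi:\R^3\to\C^2$ which has no zeros and tends to $(0,1)$ defines a map $\Psi/|\Psi|$ from $S^3=\R^3\cup\{\infty\}$ to $S^3$. Its degree, written $\deg\Psi$, is the topological charge. A \emph{skyrmion} is a solitary wave of nonzero charge.

Topology alone does not protect this charge, since the total density $|\Psi|^2$ may pass through zero. Indeed, the first skyrmions proposed in condensates were energetically unstable (cf.~\cite{AS,RA}). Battye, Cooper and Sutcliffe \cite{BCS} then found stable skyrmions numerically, both at rest and in motion, in a weakly immiscible mixture with the total density held constant. They regarded phase separation as essential for stability. For charges larger than two, they left open the stability under perturbations without axial symmetry. For trapped condensates see \cite{SR,WAS}, for simulations of moving skyrmions see \cite{KS}, and for a survey of related ring solitons see \cite{RV}.

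Lin and Wei \cite{LW} observed that these skyrmions had not been obtained rigorously. For a planar focusing--defocusing system they constructed spike-vortex solutions, which have spikes in one component and a vortex in the other. These define $S^2$-valued half-skyrmions. For a single condensate in $\R^3$, travelling waves were constructed in \cite{BOS,BGS,Ma2}, and Chiron and Mari\c{s} \cite{CM} proved that the set of global minimizers of the energy at fixed momentum is orbitally stable. For coupled systems, see \cite{Al} on an impurity model and \cite{LM,KMM} on the line. We know of no earlier proof that (\ref{gp}) has a stable solution of nonzero charge. Global minimization cannot give one here: as we shall see, the global minimizers have charge zero.

In this paper we construct stable skyrmions of all charges. The underlying picture is a large vortex ring in $\psi_2$ whose core is filled by $\psi_1$, with the phase of $\psi_1$ winding along the ring. Thus a spike-vortex is twisted and closed into a loop. Let $S(r)e^{i\theta}$ be the planar vortex of degree one:
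\begin{equation}\label{S}
S''+\frac1rS'-\frac1{r^2}S+S-S^3=0,\qquad S(0)=0,\quad S(\infty)=1,\quad S>0 \text{ for } r>0.
\end{equation}
Our only assumption is
\begin{equation}\label{H}
\Lambda:=\inf\operatorname{spec}\big(-\kappa\Delta_{\R^2}+\beta S^2\big)<\sqrt\gamma .
\end{equation}
It is a criterion for condensation in the core, of the kind introduced by Witten \cite{W}. By Lemma~\ref{Lambda} below, $\Lambda<\beta$, and (\ref{H}) holds whenever
\begin{equation}\label{H'}
\beta\Big(1-\frac15e^{-\kappa/\beta}\Big)<\sqrt\gamma .
\end{equation}
This includes all mixtures with $\beta^2\le\gamma$. It also includes a neighborhood of $\kappa=\beta=\gamma=1$, which contains the regime of \cite{BCS} and the $^{87}$Rb mixture of \cite{H}, where $\kappa=1$ and the scattering lengths are in the ratio $1.03:1:0.97$.

Fix any $\mu$ with
\begin{equation}\label{mu}
\Lambda<\mu<\min(\beta,\sqrt\gamma),
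\end{equation}
and put $\psi_1=e^{-i\mu t}u$, $\psi_2=e^{-it}v$, $\Psi=(u,v)$. Then (\ref{gp}) becomes
\begin{equation}\label{nls}
\begin{cases}
i\pp_tu=-\kappa\Delta u+(\gamma|u|^2+\beta|v|^2-\mu)u,\\
i\pp_tv=-\Delta v+(\beta|u|^2+|v|^2-1)v.
\end{cases}
\end{equation}
A travelling wave $\Psi(x_1,x_2,x_3-ct)$ satisfies
\begin{equation}\label{tw}
\begin{cases}
\kappa\Delta u=ic\,\pp_3u+(\gamma|u|^2+\beta|v|^2-\mu)u,\\
\Delta v=ic\,\pp_3v+(\beta|u|^2+|v|^2-1)v.
\end{cases}
\end{equation}
The energy is
\[
E(\Psi)=\int_{\R^3}\kappa|\nabla u|^2+|\nabla v|^2+W(\Psi),\qquad
W=\frac12(1-|v|^2)^2+\beta|u|^2|v|^2+\frac\gamma2|u|^4-\mu|u|^2 .
\]
With $\dot H^1=\{w\in L^6:\nabla w\in L^2\}$, the energy space and its distance are
\begin{gather*}
\cE=\{(u,v):\ u\in H^1,\ v-1\in\dot H^1,\ |v|^2-1\in L^2\},\\
d(\Psi,\Psi')=\|u-u'\|_{H^1}+\|\nabla v-\nabla v'\|_{L^2}+\big\||v|^2-|v'|^2\big\|_{L^2}.
\end{gather*}
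Every field of finite energy lies in $\cE$ after $v$ is multiplied by a constant phase (cf.~\cite{G}). Writing $v=1+w_1+iw_2$, we define the momentum by
\begin{equation}\label{P}
P(\Psi)=\int_{\R^3}\im(\bar u\,\pp_3u)+(2w_1+w_2^2)\,\pp_3w_2 .
\end{equation}
This integral converges absolutely on $\cE$, and it equals the usual $\int\im(\bar\Psi\cdot\pp_3\Psi)$ when $\Psi-(0,1)$ has compact support. Our first result is the existence of skyrmions.

\begin{thm}\label{T1}
Assume (\ref{H}) and (\ref{mu}). There are $p_*,a_*,\rho_0>0$ such that, for every $p\ge p_*$ and every integer $Q$ with
\begin{equation}\label{range}
|Q|\le a_*\,p^{1/4}(\log p)^{-1/2},
\end{equation}
there is a nonempty set $\cS_{p,Q}\subset\cE$, compact up to translations, whose elements $\Psi$ have the following properties.
\begin{itemize}
\item[(i)] $\Psi$ is a real analytic solution of (\ref{tw}) for some $c>0$, it tends to $(0,1)$ at infinity, and
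\[
P(\Psi)=p,\qquad |\Psi|\ge\rho_0\ \text{ in }\R^3,\qquad \deg\Psi=Q .
\]
\item[(ii)] $\Psi$ is a local minimizer of $E$ on $\{P=p\}$. It is not a global minimizer if $Q\ne0$.
\item[(iii)] Define $R$ by $p=2\pi^2R^2$. As $p\to\infty$, uniformly in $Q$ and $\Psi$,
\[
E(\Psi)=(1+o(1))\,4\pi^2R\log R,\qquad c=(1+o(1))\,\frac{\log R}{R}.
\]
\end{itemize}
\end{thm}

In particular, every integer occurs as a charge at all sufficiently large momenta. All of these skyrmions are stable.

\begin{thm}\label{T2}
Each set $\cS_{p,Q}$ is orbitally stable: for every $\varepsilon>0$ there is $\varepsilon'>0$ such that, if $\Psi_0\in\cE$ and $d(\Psi_0,\cS_{p,Q})<\varepsilon'$, then the solution of (\ref{nls}) with data $\Psi_0$ satisfies
\[
\sup_{t\in\R}\,d\big(\Psi(t),\cS_{p,Q}\big)\le\varepsilon .
\]
\end{thm}

Both theorems rest on an energy barrier. For $p\ge0$ let
\[
I(p)=\inf\{E(\Psi):\Psi\in\cE,\ P(\Psi)=p\}.
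\]
Fields in $\cE$ need not be continuous, so we define their charge by averaging, as in \cite{BN}. Let $M_\ell$ be convolution with a standard radial mollifier supported in the ball $B_\ell$.

\begin{thm}\label{T3}
Assume (\ref{H}) and (\ref{mu}). There are $\ell,\delta_0,p_0>0$ such that every $\Psi$ in the open set
\[
\cU=\{\Psi\in\cE:\ P(\Psi)>p_0,\ E(\Psi)<I(P(\Psi))+\delta_0\}
\]
satisfies $|M_\ell\Psi|\ge2\rho_0$ in $\R^3$. The set $\cU$ contains all the sets $\cS_{p,Q}$ and is invariant under (\ref{nls}). For all data in $\cU$, the charge $Q_\ell(\Psi):=\deg M_\ell\Psi$ is conserved for all time.
\end{thm}

\noindent{\bf Remarks.}
1.~Phase separation is thus not needed for the stability of moving skyrmions, and stability holds for charges larger than two without any symmetry.

\noindent 2.~The sets $\cS_{p,Q}$ are invariant under translations and phase rotations of $u$. As in \cite{CM}, stability is that of the set. We do not prove that it is a single orbit.

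\noindent 3.~We make no claim about skyrmions at rest, or about strongly immiscible mixtures for which (\ref{H}) fails.

\medskip
The difficulty is that the barrier has height of order one, while the energy is of order $R\log R$. We avoid expanding the energy to that precision. Given an almost minimizing field and any point, we choose a plane through the point, parallel to the direction of motion, which halves the momentum. The two fields obtained by reflection are again almost minimizing. As $p\to\infty$ they converge near the point to entire minimizers with a plane of symmetry. We show that such minimizers depend on only two variables and, under (\ref{mu}), have no zeros. The use of bisecting planes for exact minimizers is due to Lopes \cite{Lo} and Mari\c{s} \cite{Ma1}. Once the barrier is known, we twist the core of a global minimizer at a cost $O(Q^2R^{-1}\log R)$ and minimize in the resulting topological sector. This last step is analogous to the construction of permanent currents in a fixed solid torus (cf.~\cite{RS}).

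Throughout, (\ref{mu}) is assumed. The letter $C$ denotes positive constants depending only on $\kappa,\beta,\gamma,\mu$, unless stated otherwise. We write $E(\Psi;A)$ and $P(\Psi;A)$ for the integrals over a set $A$. Cylindrical coordinates are $(r,\theta,x_3)$, and \emph{axisymmetric} means independent of $\theta$. A plane is \emph{vertical} if it is parallel to the $x_3$-axis.

Section~2 treats the vortex and the energy space, and Section~3 the function $I$. The Liouville theorem is proved in Section~4 and the barrier in Section~5. Section~6 gives compactness, and Section~7 produces fields of each charge below the barrier. The theorems are proved in Sections~8 and~9.

\section{Properties of the Vortex and the Energy Space}

We first justify (\ref{H'}).

\begin{lem}\label{Lambda}
$0\le\Lambda\le\beta(1-\frac15e^{-\kappa/\beta})$.
\end{lem}
\begin{proof}
Regard $g=S/r$ and $h=(1+r^2)^{-1/2}$ as smooth positive radial functions on $\R^4$. They satisfy $\Delta g+(1-r^2g^2)g=0$ and $\Delta h+(1-r^2h^2)h=-3h^5$. Hence $\operatorname{div}(h^2\nabla(g/h))>0$ where $g\ge h$. Since $g/h\to1$ at infinity, the maximum principle gives $g\le h$, that is, $S^2\le1-(1+r^2)^{-1}$. The test function $e^{-ar^2/2}$ on $\R^2$ now gives
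\[
\Lambda\le\kappa a+\beta-\beta a\int_0^\infty\frac{e^{-at}}{1+t}\,dt .
\]
The integral is at least $\int_a^\infty t^{-1}e^{-t}dt\ge\log(1/a)-0.58$. For $a=\frac15e^{-\kappa/\beta}$ this exceeds $1+\kappa/\beta$, so $\Lambda\le\beta(1-a)$.
\end{proof}

The potential can be written as
\[
W=\tfrac12(1-|v|^2-\mu|u|^2)^2+(\beta-\mu)|u|^2|v|^2+\tfrac12(\gamma-\mu^2)|u|^4 .
\]
Put $\eta=|v|^2-1$. Using (\ref{mu}) and $|u|^2=|u|^2|v|^2-\eta|u|^2$, we get
\begin{equation}\label{W}
C^{-1}W\le\eta^2+|u|^2+|u|^4\le CW .
\end{equation}
Let $w=v-1$. Since $2w_1=\eta-|w|^2$, separating the cases $|w|\le1$ and $|w|>1$ gives
\begin{equation}\label{w1}
w_1^4\le C(\eta^2+|w|^6).
\end{equation}
Hence $2w_1+w_2^2=\eta-w_1^2$ belongs to $L^2$. The integrand of (\ref{P}) is therefore in $L^1$, and
\begin{equation}\label{PE}
|P|\le C(E+E^2).
\end{equation}
This integrand equals $\im(\bar\Psi\cdot\pp_3\Psi)+\pp_3(w_1w_2-w_2+w_2^3/3)$. Consequently
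\begin{equation}\label{varP}
P(\Psi+\zeta)-P(\Psi)=\int_{\R^3}\im\big(\bar\zeta\cdot\pp_3(2\Psi+\zeta)\big)
\end{equation}
for $\zeta\in C_c^\infty$. The map $\zeta\mapsto\Psi+\zeta$ is continuous from $H^1$ to $\cE$, because $v\in L^\infty+L^6$. By the next lemma, (\ref{varP}) thus holds for all $\zeta\in H^1$.

\begin{lem}\label{split}
$E$ and $P$ are continuous on $\cE$. If $E(\Psi_n)$ is bounded, then along a subsequence there are $\Psi,\widetilde\Psi_n\in\cE$ such that $\Psi_n\rightharpoonup\Psi$ in $H^1_{loc}$ and
\begin{equation}\label{BL}
F(\Psi_n)=F(\Psi)+F(\widetilde\Psi_n)+o(1)\qquad\text{for }F=E\text{ and }F=P .
\end{equation}
If moreover $E(\Psi_n)\to E(\Psi)$, then $d(\Psi_n,\Psi)\to0$.
\end{lem}
\begin{proof}
We use coordinates of the type introduced by G\'erard \cite{G}. Put $b=w_2$, $\tilde b=M_1b$ and $a=w_1+\tilde b^2/2$. Then
\begin{gather*}
\|\tilde b\|_{L^6\cap L^\infty}+\|\nabla\tilde b\|_{L^2}+\|b-\tilde b\|_{H^1}\le C\|\nabla b\|_{L^2},\\
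\eta-w_1^2=2w_1+w_2^2=2a+(b-\tilde b)(b+\tilde b),\qquad \nabla w_1=\nabla a-\tilde b\nabla\tilde b .
\end{gather*}
By these formulas and (\ref{w1}), $\xi=(u,a,b)$ lies in the Hilbert space $X=H^1\times H^1\times\dot H^1$, with norm bounded in terms of $E(\Psi)$. It depends continuously on $\Psi$, since $w_1\in L^4$ does so by (\ref{w1}) and dominated convergence.

Conversely, each $\xi\in X$ defines $\Psi[\xi]=(u,\,1+a-\tilde b^2/2+ib)\in\cE$. The quantities $u$, $|u|^2$, $\nabla\Psi$, $\eta$ and $2w_1+w_2^2$ are continuous polynomial maps from $X$ to $L^2$. Thus $\cE$ is homeomorphic to $X$, and $E,P$ are Lipschitz on bounded subsets of $X$.

Pass to a subsequence with $\xi_n=\xi+y_n$ and $y_n\rightharpoonup0$ in $X$. Put $\Psi=\Psi[\xi]$ and $\widetilde\Psi_n=\Psi[y_n]$. By the Lipschitz bound and density, it suffices to prove (\ref{BL}) when $\xi\in C_c^\infty$. Then $\Psi_n-\widetilde\Psi_n$ is supported in a fixed ball $B$. It converges to $\Psi-(0,1)$ strongly in $H^1$, since $M_1y_n\to0$ in $C^1_{loc}$. Also $\widetilde\Psi_n\rightharpoonup(0,1)$ in $H^1(B)$. The integrals over $B$ of $W$ and of the momentum density are weakly continuous on $H^1(B)$, by Rellich's theorem. For the gradient terms we expand the squares. This proves (\ref{BL}).

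Finally, if $E(\Psi_n)\to E(\Psi)$, then $E(\widetilde\Psi_n)\to0$. So $\widetilde\Psi_n\to(0,1)$ in $\cE$, and $y_n\to0$ in $X$.
\end{proof}

For $\Psi\in\cE$ the field $M_\ell\Psi$ is smooth and tends to $(0,1)$ at infinity. By Sobolev's inequality,
\begin{equation}\label{Ml}
\|M_\ell\Psi-M_\ell\Psi'\|_{L^\infty}\le C_\ell\,d(\Psi,\Psi').
\end{equation}

\begin{lem}\label{vort}
For each $\ell\in(0,1]$ there are $\sigma,K>0$ such that, for all $\Psi\in\cE$:
\begin{itemize}
\item[(1)] if $|M_\ell v(x)|\le\frac12$, then $E(\Psi;B_\ell(x))\ge\sigma$;
\item[(2)] if $|M_\ell v|>\frac12$ everywhere, then $|P(\Psi)|\le KE(\Psi)$.
\end{itemize}
\end{lem}
\begin{proof}
Poincar\'e's inequality and (\ref{W}) give
\begin{equation}\label{poinc}
(1-|M_\ell v(x)|)^2\le C_\ell\,E(\Psi;B_\ell(x)),
\end{equation}
which proves (1). In case (2), write $M_\ell v=|M_\ell v|e^{i\varphi}$ with $\varphi\to0$ at infinity. Then $\|\nabla\varphi\|_{L^2}\le2\|\nabla v\|_{L^2}$ and $\Phi=(0,e^{i\varphi})\in\cE$. The momentum density of $\Phi$ is integrable and is the $x_3$-derivative of a function of $\varphi$, so $P(\Phi)=0$. Integrating (\ref{poinc}) in $x$ and using $\|v-M_\ell v\|_{L^2}\le\|\nabla v\|_{L^2}$, we get $\|\Psi-\Phi\|_{H^1}^2\le C_\ell E(\Psi)$. Now apply (\ref{varP}) at $\Phi$.
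\end{proof}

The Cauchy problem is treated as for one component (cf.~\cite{G}).

\begin{lem}\label{cauchy}
For $\Psi_0\in\cE$, the system (\ref{nls}) has a unique solution in $\Psi_0+C(\R;H^1)$ with data $\Psi_0$. It conserves $E$ and $P$.
\end{lem}
\begin{proof}
Let $V=M_1v_0$. It is bounded, and $\nabla V$ and $|V|^2-1$ belong to every $H^k$, by (\ref{poinc}). The function $\zeta=\Psi-(0,V)$ has data in $H^1$ and must solve
\[
i\pp_t\zeta+\operatorname{diag}(\kappa,1)\Delta\zeta=f+G(x,\zeta).
\]
Here $f\in\bigcap_kH^k$, and $G$ is a cubic polynomial in $\zeta,\bar\zeta$ without constant term, whose coefficients are bounded together with all their derivatives. This problem is $H^1$-subcritical. Kato's method \cite[Chapters 4 and 5]{Ca} gives a unique local solution, for a time depending only on $\|\zeta(0)\|_{H^1}$, with continuous dependence and persistence of $H^2$ regularity.

Conservation follows for $H^2$ solutions by differentiating $E$ and (\ref{varP}), and in general by approximation. The energy bounds $\|u\|_{H^1}$ and $\|\nabla v\|_{L^2}$, while
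\[
\Big|\frac d{dt}\|v-V\|_{L^2}\Big|\le\|\Delta V\|_{L^2}+\|V\|_{L^\infty}\big\|\eta+\beta|u|^2\big\|_{L^2}
\]
is bounded as well. Hence the solution is global.
\end{proof}

\begin{lem}\label{reg}
Every $H^1_{loc}(\R^3)$ solution of (\ref{tw}) with $|c|\le1$ is real analytic and satisfies $|\Psi|+|\nabla\Psi|+|\nabla^2\Psi|\le C_1$, where $C_1$ depends only on $\kappa,\beta,\gamma,\mu$. If $c=0$, then $|v|\le1$.
\end{lem}
\begin{proof}
Smoothness and analyticity follow from elliptic regularity. From (\ref{tw}),
\begin{equation}\label{sub}
\frac\kappa2\Delta|u|^2\ge\Big(\gamma|u|^2+\beta|v|^2-\mu-\frac{c^2}{4\kappa}\Big)|u|^2,\qquad
\frac12\Delta|v|^2\ge\Big(|v|^2-1-\frac{c^2}4\Big)|v|^2 .
\end{equation}
By the Keller--Osserman bound, a function $f\ge0$ with $\Delta f\ge af(f-b)$ on $\R^3$, where $a,b>0$, satisfies $f\le b$. This bounds $u$ and $v$. Interior estimates bound the derivatives.
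\end{proof}

\section{Approximate Vortex Rings and Energy Estimates}

We shall use two operations on $\cE$. The first is the dilation $\Psi^t(x)=\Psi(x_1/\sqrt t,x_2/\sqrt t,x_3)$, which is continuous in $(t,\Psi)$. It satisfies
\begin{equation}\label{dil}
P(\Psi^t)=tP(\Psi),\qquad E(\Psi^t)=E(\Psi)+(t-1)T(\Psi),
\end{equation}
where $T(\Psi)=\int\kappa|\pp_3u|^2+|\pp_3v|^2+W\in[0,E(\Psi)]$.

The second is reflection. A vertical plane bounds two half-spaces $H^\pm$. Let $\Psi^\pm\in\cE$ be the even extension of $\Psi|_{H^\pm}$. Then
\begin{equation}\label{refl}
E(\Psi^\pm)=2E(\Psi;H^\pm),\qquad P(\Psi^\pm)=2P(\Psi;H^\pm).
\end{equation}
We say that the plane \emph{bisects} $\Psi$ if $P(\Psi;H^+)=P(\Psi;H^-)$.

Complex conjugation changes the sign of $P$. Hence the excess
\[
D(\Psi)=E(\Psi)-I(|P(\Psi)|)
\]
is nonnegative. The concavity argument in the next lemma is that of \cite{BGS}.

\begin{lem}\label{conc}
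$I$ is finite, nondecreasing and concave on $[0,\infty)$, with $I(0)=0$. There is $c_0>0$ such that $I(p)\ge c_0\min(p,1)$. For $p>0$ and $q\in\R$,
\begin{equation}\label{lip}
I(|q|)\ge I(p)-\frac{I(p)}p\,|p-q| .
\end{equation}
\end{lem}
\begin{proof}
Finiteness and monotonicity follow from (\ref{dil}), and the lower bound from (\ref{PE}). If $P(\Psi)=p$ and $0<t<p$, some half-space $\{x_1<s\}$ carries momentum $t$. So (\ref{refl}) gives $I(2t)+I(2p-2t)\le2I(p)$. Together with monotonicity and $I(0)=0$, this implies concavity. Finally, (\ref{lip}) follows from concavity if $0\le q\le p$, from monotonicity if $q>p$, and from $I\ge0$ if $q<0$.
\end{proof}

Next we express the momentum of an axisymmetric field through its vortices. Fix a smooth $1$-form $\alpha$ on $\C$ with $\alpha=d\arg z$ for $|z|\ge\frac12$. On the half-plane $\{r>0\}$ define $J$ by $v^*d\alpha=J\,dx_3\wedge dr$. Then $|J|\le C|\nabla v|^2$, and $J=0$ where $|v|\ge\frac12$. If $|v|\ge\frac12$ on the boundary of a disc $B$, then $\int_BJ=2\pi\deg(v,\pp B)$.

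\begin{lem}\label{mom}
If $\Psi\in\cE$ is axisymmetric and Lipschitz, then
\[
\Big|P(\Psi)-\pi\int r^2J\,dr\,dx_3\Big|\le CE(\Psi).
\]
\end{lem}
\begin{proof}
The contribution of $u$ is $O(E)$. Write $z=1+w_1+iw_2$ and consider the $1$-forms $\vartheta=(2w_1+w_2^2)\,dw_2$ and $\lambda=\im(\bar z\,dz)$ on $\C$. Since $d\vartheta=d\lambda$, the form $\vartheta-\lambda+\alpha$ is closed near $z=1$. Hence
\[
\vartheta=(\lambda-\alpha)+dG+\alpha',
\]
where $G\in C_c^\infty(\C)$, $\alpha'$ vanishes near $1$, and $d\alpha'=d\alpha$. We pull back by $v$ and integrate the $dx_3$-component over $\R^3$.

The first term gives $O(E)$, because $|\lambda-\alpha|\le C|1-|z|^2|$. As $v-1$ is Lipschitz and in $L^6$, it tends to $0$ at infinity. So $v^*\alpha'=A_r\,dr+A_3\,dx_3$ has bounded support. It follows that $\pp_3G(v)$ is integrable, and its integral is zero. Finally $J=\pp_3A_r-\pp_rA_3$, so $2\pi\int rA_3\,dr\,dx_3=\pi\int r^2J\,dr\,dx_3$.
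\end{proof}

\begin{lem}\label{upper}
As $R\to\infty$, $I(2\pi^2R^2)\le(1+o(1))\,4\pi^2R\log R$. In particular $I(p)/p\to0$.
\end{lem}
\begin{proof}
With $y=r+ix_3$, take the usual vortex ring
\[
u=0,\qquad v=\min(|y-R|,1)\,\frac{y-R}{|y-R|}\,\frac{|y+R|}{y+R}.
\]
The gradient of its phase has length $2R/(|y-R||y+R|)$. The region $1<|y-R|<R$ contributes $4\pi^2R\log R+O(R)$ to the energy, and the rest contributes $O(R)$. By Lemma~\ref{mom}, $|P|=2\pi^2R^2+O(R\log R)$. The claim follows since $I$ is nondecreasing.
\end{proof}

\section{A Liouville Theorem}

We call $\Psi\in H^1_{loc}(\R^n;\C^2)$, $n=2,3$, an \emph{entire minimizer} if $E(\Psi;B)\le E(\Psi+\zeta;B)$ for every ball $B$ and every $\zeta\in C_c^\infty(B)$. The inequality then holds for all $\zeta\in H^1_0(B)$. Entire minimizers solve (\ref{tw}) with $c=0$, so Lemma~\ref{reg} applies to them.

We first show that their energy grows more slowly than area. The proof uses the averaged projection of Hardt, Kinderlehrer and Lin \cite{HKL}. For growth bounds in the scalar case, see also \cite{GM}.

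\begin{lem}\label{growth}
Every entire minimizer on $\R^3$ satisfies $E(\Psi;B_R)\le CR^{3/2}\log R$ for large $R$.
\end{lem}
\begin{proof}
Interpolating linearly between $\Psi$ and $(0,1)$ in a shell of width one gives $E(\Psi;B_{2R})\le CR^2$. Let $h=\sqrt R$. There is then a shell $A=B_{s+1}\setminus B_{s-h}\subset B_{2R}\setminus B_R$ with $E(\Psi;A)\le CR^{3/2}$. Take $0\le\chi\le1$ with $\chi=0$ in $B_{s-h}$, $\chi=1$ outside $B_s$ and $|\nabla\chi|\le1/h$. The function $\tilde v=1+\chi(v-1)$ satisfies
\[
|\tilde v|\le1,\qquad\int_A|\nabla\tilde v|^2\le CR^{3/2}.
\]

For $a\in\C$ with $|a|<\frac12$, define the following maps of the closed unit disc:
\[
m_a(z)=\frac{z-a}{1-\bar az},\qquad \Pi(z)=\frac z{\max(|z|,1/R)},\qquad\Pi_a=m_a^{-1}\circ\Pi\circ m_a .
\]
The map $\Pi_a$ is the identity on the unit circle, and $|\Pi_a(z)|=1$ if $|z-a|\ge2/R$. Moreover
\[
|\nabla\Pi_a(z)|\le\frac C{\max(|z-a|,1/R)},\qquad\text{and hence}\qquad|\Pi_a(z)-z|\le C(1-|z|).
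\]
Averaging over $a$, we find a value of $a$ for which $V=\Pi_a(\tilde v)$ satisfies
\[
\int_A|\nabla V|^2+(1-|V|^2)^2\le C\log R\int_A|\nabla\tilde v|^2+CR^{-2}|A|\le CR^{3/2}\log R .
\]

Note that $V=1$ in $B_{s-h}$. Let $\Phi=(0,V)$ in $B_s$, and let $\Phi$ interpolate linearly in $|x|$ between $(0,V)$ and $\Psi$ in $B_{s+1}\setminus B_s$. In this last shell $\tilde v=v$. So by (\ref{W}) we have there $|\Psi-(0,V)|^2\le CW(\Psi)$ and $W(\Phi)\le CW(\Psi)$. Therefore $E(\Psi;B_{s+1})\le E(\Phi;B_{s+1})\le CR^{3/2}\log R$.
\end{proof}

\begin{lem}\label{even}
An entire minimizer on $\R^3$ which is even in $x_1$ is independent of $x_1$.
\end{lem}
\begin{proof}
Identify $\C^2$ with $\R^4$. The second variation
\[
\mathcal B(\zeta,\zeta)=\int\kappa|\nabla\zeta_1|^2+|\nabla\zeta_2|^2+\tfrac12W''(\Psi)[\zeta,\zeta]
\]
is nonnegative for compactly supported $\zeta\in H^1$. The function $\pp_1\Psi$ solves the linearized equation and vanishes on $\{x_1=0\}$. Let $Z=\pp_1\Psi$ for $x_1>0$ and $Z=0$ for $x_1\le0$. This is a Lipschitz function.

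Let $\chi_R$ be a cutoff equal to $1$ in $B_R$ and supported in $B_{2R}$, with $|\nabla\chi_R|\le C/R$. Testing the linearized equation with $\chi_R^2Z$ and using Lemma~\ref{growth}, we get
\[
\mathcal B(\chi_RZ,\chi_RZ)=\int(\kappa|Z_1|^2+|Z_2|^2)|\nabla\chi_R|^2\le CR^{-2}E(\Psi;B_{2R})\to0 .
\]
For fixed $\zeta\in C_c^\infty$ and large $R$ we have $\mathcal B(Z,\zeta)=\mathcal B(\chi_RZ,\zeta)$. This tends to $0$ by the Cauchy--Schwarz inequality for $\mathcal B$. Thus $Z$ solves the linearized equation in all of $\R^3$. This is an elliptic system with analytic coefficients, so $Z$ is analytic. As $Z$ vanishes in a half-space, $Z\equiv0$.
\end{proof}

We need the following theorem of Shafrir, Sandier and Mironescu \cite{Sh,Sa1,Mi}: \emph{an entire minimizer $v:\R^2\to\C$ of $\int|\nabla v|^2+\frac12(1-|v|^2)^2$ is either a constant of modulus one or, up to a translation and a constant phase, $S(r)e^{\pm i\theta}$.}

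\begin{lem}\label{planar}
There is $\rho_0>0$ such that every entire minimizer on $\R^3$ which is independent of $x_1$ satisfies $|\Psi|\ge4\rho_0$.
\end{lem}
\begin{proof}
The class of such fields is invariant under translations, and compact in $C^1_{loc}$ by Lemma~\ref{reg}. It is therefore enough to show that none of them has a zero.

Using perturbations which are independent of $x_1$ on a long interval, we see that $\Psi$ is an entire minimizer on $\R^2$. From now on we work in $\R^2$. Lemma~\ref{growth} gives $E(\Psi;B_R)=o(R)$. Hence there are annuli $A_k=B_{R_k+1}\setminus B_{R_k}$ with $R_k\to\infty$ and $E(\Psi;A_k)\to0$.

Let $f_k$ equal $|u|$ in $B_{R_k}$ and interpolate linearly between $|u|$ and $u$ in $A_k$. By (\ref{W}), $E((f_k,v);A_k)\le CE(\Psi;A_k)\to0$. For real $\phi\in C_c^\infty$, the inequality $|\nabla|u||\le|\nabla u|$ and comparison with $(f_k+\phi,v)$ give
\[
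E\big((|u|,v);B_{R_k}\big)\le E(\Psi;B_{R_k})\le E\big((|u|+\phi,v);B_{R_k}\big)+o(1).
\]
The difference of the two outer energies does not depend on $k$ when $k$ is large. So adding $\phi$ cannot lower the energy of $(|u|,v)$, and $|u|$ is a weak solution of
\[
-\kappa\Delta|u|+(\gamma|u|^2+\beta|v|^2-\mu)|u|=0 .
\]
By the strong maximum principle, either $u$ has no zeros or $u\equiv0$.

If $\Psi$ has a zero, then $u\equiv0$, and $v$ is a vortex of degree $\pm1$ by the theorem quoted above. The second variation in the direction $(\phi,0)$ now gives
\[
\int_{\R^2}\kappa|\nabla\phi|^2+(\beta S^2-\mu)\phi^2\ge0\qquad\text{for all }\phi\in C_c^\infty .
\]
This contradicts $\mu>\Lambda$.
\end{proof}

\section{The Energy Barrier}

\begin{lem}\label{limit}
If $P(\Psi_n)\to\infty$ and $D(\Psi_n)\to0$, then a subsequence converges weakly in $H^1_{loc}(\R^3)$ to an entire minimizer.
\end{lem}
\begin{proof}
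Let $\varepsilon_n=I(P(\Psi_n))/P(\Psi_n)$, which tends to $0$ by Lemma~\ref{upper}. By (\ref{lip}) and (\ref{varP}), every $\zeta\in H^1$ satisfies
\begin{equation}\label{almost}
E(\Psi_n)\le E(\Psi_n+\zeta)+D(\Psi_n)+\varepsilon_n\int|\zeta|\,|\pp_3(2\Psi_n+\zeta)| .
\end{equation}
First take $\zeta=-\chi^4\Psi_n$, with $\chi\in C_c^\infty$ and $0\le\chi\le1$. The quartic part of $W$ is at least $|\Psi|^4/C$, so
\[
W\big((1-\chi^4)\Psi\big)-W(\Psi)\le-C^{-1}\chi^4|\Psi|^4+C\chi^4|\Psi|^2 .
\]
For $f=u$ and $f=v$, Young's inequality gives
\[
\big|\nabla\big((1-\chi^4)f\big)\big|^2-|\nabla f|^2\le-\tfrac12\chi^4|\nabla f|^2+C_\chi\chi^2|f|^2 .
\]
The last integrand in (\ref{almost}) is at most $\chi^4|\nabla\Psi_n|^2+C_\chi\chi^2|\Psi_n|^2$. Hence, for large $n$,
\[
\int\chi^4\big(|\nabla\Psi_n|^2+|\Psi_n|^4\big)\le C_\chi\Big(1+\int\chi^2|\Psi_n|^2\Big).
\]
By the Cauchy--Schwarz inequality, $\Psi_n$ is bounded in $H^1_{loc}$.

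Let $\Psi$ be a weak limit and fix $\zeta\in C_c^\infty(B)$. The difference $E(\Psi_n+\zeta)-E(\Psi_n)$ is an integral over $B$ which is affine in $\nabla\Psi_n$, and $\Psi_n\to\Psi$ in $L^4(B)$. We may therefore pass to the limit in (\ref{almost}), and obtain $E(\Psi;B)\le E(\Psi+\zeta;B)$.
\end{proof}

With $C_1$ from Lemma~\ref{reg} and $\rho_0$ from Lemma~\ref{planar}, we now fix $\ell\in(0,1]$ such that
\begin{equation}\label{ell}
2C_1\ell\le\rho_0 .
\end{equation}
The following is the key lemma.

\begin{lem}\label{barrier}
There are $p_0,\delta_0>0$ such that $P(\Psi)>p_0$ and $D(\Psi)<\delta_0$ imply $|M_\ell\Psi|\ge2\rho_0$ in $\R^3$.
\end{lem}
\begin{proof}
Otherwise, after translations, there are $\Psi_n\in\cE$ with
\[
P(\Psi_n)\to\infty,\qquad D(\Psi_n)\to0,\qquad|M_\ell\Psi_n(0)|<2\rho_0 .
\]
The function $g(s)=P(\Psi_n;\{x_1\cos s+x_2\sin s>0\})$ is continuous, and $g(0)+g(\pi)=P(\Psi_n)$. So some vertical plane through the origin bisects $\Psi_n$. After a rotation about the $x_3$-axis, this plane is $\{x_1=0\}$. By (\ref{refl}),
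\[
P(\Psi_n^\pm)=P(\Psi_n),\qquad D(\Psi_n^+)+D(\Psi_n^-)=2D(\Psi_n).
\]
Since $D\ge0$, Lemma~\ref{limit} applies to all three sequences $\Psi_n$, $\Psi_n^+$ and $\Psi_n^-$. Let $\Psi$ be the limit of $\Psi_n$ along a subsequence. Then $\Psi$ and its two even extensions $\Psi^\pm$ are entire minimizers. By Lemma~\ref{even}, $\Psi^\pm$ are independent of $x_1$, and hence so is $\Psi$. Lemmas~\ref{planar} and~\ref{reg} give $|M_\ell\Psi(0)|\ge4\rho_0-C_1\ell>2\rho_0$. This is a contradiction, because $M_\ell\Psi_n(0)\to M_\ell\Psi(0)$.
\end{proof}

These constants define the set $\cU$ of Theorem~\ref{T3}. It is open, since $E$ and $P$ are continuous and $I$ is continuous on $(0,\infty)$. By (\ref{Ml}), \emph{the charge $Q_\ell$ is locally constant on $\cU$}. Also, if $|\nabla\Psi|\le2C_1$, then $|\Psi-M_\ell\Psi|\le\rho_0$ by (\ref{ell}). A linear homotopy therefore gives
\begin{equation}\label{true}
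\Psi\in\cU,\quad|\nabla\Psi|\le2C_1\quad\Longrightarrow\quad|\Psi|\ge\rho_0,\quad\deg\Psi=Q_\ell(\Psi).
\end{equation}

We shall compute degrees as follows. Let $\omega$ be a smooth $2$-form on $\C$ of integral one, supported in $\{|z|<\nu\}$ with $0<\nu<1$. The form $\Omega=\frac1{2\pi}\,d\arg z_1\wedge\omega(z_2)$ is smooth on $S^3\subset\C^2$ and vanishes near $(0,1)$. We orient $S^3$ so that $\int\Omega=1$. If $\Phi$ is smooth, has no zeros and tends to $(0,1)$, then
\begin{equation}\label{deg}
\deg\Phi=\int_{\R^3}(\Phi/|\Phi|)^*\Omega .
\end{equation}
If $\nu$ is small in terms of $\sup|\Phi|$, the integrand vanishes where $|\Phi_2|\ge\frac12$.

\section{Compactness Below the Barrier}

Let $\sigma,K$ be the constants of Lemma~\ref{vort} for our $\ell$. Put
\[
\delta=\tfrac14\min(c_0,\sigma,\delta_0,1).
\]
By Lemma~\ref{upper} there is $p_1\ge p_0+2$ such that, for all $p\ge p_1$,
\begin{equation}\label{p1}
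I(p)+1\le\delta p,\qquad K(I(p)+1)<p .
\end{equation}
In particular $I(p-1)\ge I(p)-\delta$, by (\ref{lip}).

\begin{lem}\label{cpt}
Let $p\ge p_1$, $P(\Psi_n)\to p$ and $E(\Psi_n)\to E_\infty\le I(p)+\delta$. After translations and passage to a subsequence, $\Psi_n\in\cU$ and there is $\Phi\in\cU$ with $P(\Phi)=p$ and $Q_\ell(\Phi)=Q_\ell(\Psi_n)$ for all $n$, such that
\[
\text{either}\quad E(\Phi)<E_\infty\quad\text{or}\quad d(\Psi_n,\Phi)\to0 .
\]
\end{lem}
\begin{proof}
For large $n$ we have $\Psi_n\in\cU$ and $P(\Psi_n)>KE(\Psi_n)$. By Lemma~\ref{vort}(2), we may translate so that $|M_\ell v_n(0)|\le\frac12$. Let $\Psi$ be the limit given by Lemma~\ref{split}, and let $q=P(\Psi)$. By Lemma~\ref{vort}(1) and (\ref{BL}),
\begin{equation}\label{dich}
E(\Psi)\ge\max\big(\sigma,I(|q|)\big),\qquad E_\infty\ge E(\Psi)+I(|p-q|).
\end{equation}

\emph{Step 1: $|p-q|<1$.} From (\ref{dich}) and Lemma~\ref{conc} we get
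\[
E_\infty\ge
\begin{cases}
\sigma+I(p-1)&\text{if }q\le1,\\
I(q)+I(p-q)\ge I(1)+I(p-1)&\text{if }1\le q\le p-1,\\
I(p)+I(1)&\text{if }q\ge p+1 .
\end{cases}
\]
In each case $E_\infty\ge I(p)+3\delta$, which is false. Thus $|p-q|<1$, and
\begin{equation}\label{near}
I(p)-\delta\le E(\Psi)\le E_\infty-c_0|p-q| .
\end{equation}

\emph{Step 2: restoring the momentum.} We have $q\ge p/2$ and $E(\Psi)\le\delta p$. For $t$ between $1$ and $p/q$, (\ref{dil}) and (\ref{near}) give
\begin{equation}\label{path}
E(\Psi^t)\le E(\Psi)+2\delta|p-q|\le E_\infty-\tfrac12c_0|p-q| .
\end{equation}
Since $P(\Psi^t)>p-1$, it follows that $D(\Psi^t)\le2\delta<\delta_0$. So the whole path lies in $\cU$. Its endpoint $\Phi=\Psi^{p/q}$ has momentum $p$, and $Q_\ell(\Phi)=Q_\ell(\Psi)$.

\emph{Step 3: no charge is lost.} By (\ref{near}), $E_\infty-E(\Psi)\le2\delta<\sigma$. Choose $s$ with $E(\Psi;B_s)>E_\infty-\sigma$. By lower semicontinuity, $\Psi$ and all $\Psi_n$ with $n$ large have energy less than $\sigma$ outside $B_s$. By Lemma~\ref{vort}(1), $|M_\ell v|$ and $|M_\ell v_n|$ exceed $\frac12$ outside $B_{s+1}$.

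The fields $M_\ell\Psi_n$ are uniformly bounded. So for one small $\nu$, the integrals (\ref{deg}) for $M_\ell\Psi_n$ and $M_\ell\Psi$ reduce to $B_{s+1}$. There $M_\ell\Psi_n\to M_\ell\Psi$ in $C^1$, and the moduli are at least $2\rho_0$. Hence $Q_\ell(\Psi_n)=Q_\ell(\Psi)$ for large $n$.

Finally, suppose $E(\Phi)\ge E_\infty$. Then (\ref{path}) gives $q=p$, $\Phi=\Psi$ and $E(\Psi)=E_\infty$. By Lemma~\ref{split}, $d(\Psi_n,\Phi)\to0$.
\end{proof}

\begin{lem}\label{EL}
Let $p\ge p_1$, and let $\Psi$ be a local minimizer of $E$ on $\{P=p\}$ with $E(\Psi)\le I(p)+\delta$. Then $\Psi$ solves (\ref{tw}) with $c=T(\Psi)/p\in(0,1)$.
\end{lem}
\begin{proof}
Let $\zeta\in C_c^\infty$ and $\Psi_s=\Psi+s\zeta$. Dilating $\Psi_s$ back to momentum $p$, we see that
\[
s\mapsto E(\Psi_s)+\Big(\frac p{P(\Psi_s)}-1\Big)T(\Psi_s)
\]
has a local minimum at $s=0$. Thus $E'(\Psi)\zeta=c\,P'(\Psi)\zeta$, which is (\ref{tw}) by (\ref{varP}). We have $T(\Psi)>0$ because $P(\Psi)\ne0$, and $c\le\delta$ by (\ref{p1}).
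\end{proof}

\begin{lem}\label{axi}
For $p\ge p_1$ the infimum $I(p)$ is attained. Every minimizer is axisymmetric after a translation, and has charge zero.
\end{lem}
\begin{proof}
Existence follows from Lemma~\ref{cpt} with $E_\infty=I(p)$. For the symmetry we argue as in \cite{Lo,Ma1}. Minimizers are analytic by Lemmas~\ref{EL} and~\ref{reg}. If a vertical plane bisects a minimizer $\Psi$, then $\Psi^\pm$ are minimizers which agree with $\Psi$ on a half-space. Hence $\Psi$ is symmetric in that plane.

After a translation, both $\{x_1=0\}$ and $\{x_2=0\}$ bisect $\Psi$. Then $\Psi(-x_1,-x_2,x_3)=\Psi(x)$, so every plane containing the axis bisects $\Psi$. Thus $\Psi$ is axisymmetric. It depends on two variables, so the integrand of (\ref{deg}) vanishes.
\end{proof}

\section{Finding Fields of Charge $Q$}

In this section $p=2\pi^2R^2$ is large and $\Psi$ is an axisymmetric minimizer for $I(p)$. We put $L=\log R$ and $s=R/L^7$, and fix $\tau\in(\frac12,1)$ with $\beta\tau^2>\mu$. Discs are taken in the half-plane of the variables $(r,x_3)$.

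We use the vortex-ball lower bound of Jerrard and Sandier \cite{J,Sa2} in the following form. \emph{Fix $a>0$. Suppose that $B$ is a disc of radius at least $2s$, that $|v|>\frac12$ at all points of $B$ at distance less than $s$ from $\pp B$, and that $G:=\int_B|\nabla v|^2+a(1-|v|^2)^2\le(\log s)^4$. Then, uniformly as $s\to\infty$,}
\begin{equation}\label{balls}
G\ge(1-o(1))\,2\pi\,|\deg(v,\pp B)|\log s .
\end{equation}
This follows from \cite[Theorem 4.1]{SS} after dividing lengths by $s$. One takes balls of total radius $s/8$, so that some circle in the boundary layer misses all of them.

\begin{lem}\label{ring}
We have $I(p)=(1+o(1))\,4\pi^2R\log R$. Moreover, there is a disc $B$ of radius at least $2s$, on which $r=(1+o(1))R$, such that $|\deg(v,\pp B)|=1$ and $|v|>\tau$ at all points of $B$ at distance less than $s$ from $\pp B$.
\end{lem}
\begin{proof}
Let $Z=\{(r,x_3):|v|\le\tau\}$ and $Z'=Z\cap\{r\ge R/L^2\}$. By Lemma~\ref{reg}, $W\ge1/C$ on a disc of fixed radius about each point of $Z$. Since $E(\Psi)\le CRL$, the set $Z'$ is covered by at most $CL^3$ unit discs.

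Enlarge these discs to radius $2s$. Whenever two closed discs meet, replace them by a disc containing both, of radius at most the sum of their radii. We obtain disjoint closed discs which cover the $s$-neighborhood of $Z'$, and whose radii add up to at most $CR/L^4$.

Let $B_j$ be those whose centers have radial coordinate $r_j\ge2R/L^2$. They lie in $\{r>R/L^2\}$, so $Z\cap B_j$ is at distance at least $s$ from $\pp B_j$. They cover $Z\cap\{r\ge3R/L^2\}$. On $B_j$ we have $r=(1+o(1))r_j$ and $|r^2-r_j^2|\le CrR/L^4$. Put $d_j=\deg(v,\pp B_j)$. Since $J$ is supported in $Z$ and $\int r|J|\le CRL$, Lemma~\ref{mom} gives
\begin{equation}\label{r2}
R^2=\sum_jd_jr_j^2+O(R^2/L).
\end{equation}

By (\ref{W}), $W\ge a(1-|v|^2)^2$ for some $a>0$. The corresponding quantity $G$ on $B_j$ is at most $CL^3$. So (\ref{balls}) gives
\begin{equation}\label{r1}
I(p)\ge(1-o(1))\,4\pi^2L\sum_j|d_j|r_j .
\end{equation}
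By Lemma~\ref{upper}, $\sum|d_j|r_j\le(1+o(1))R$. Let $r_1$ be the largest $r_j$ with $d_j\ne0$. Then (\ref{r2}) gives $(1-o(1))R^2\le r_1\sum|d_j|r_j$. Hence $r_1=(1+o(1))R$ and $|d_1|=1$. We take $B=B_1$. The asymptotics of $I$ follow from (\ref{r1}) and Lemma~\ref{upper}.
\end{proof}

\begin{lem}\label{twist}
There are $p_*\ge p_1$ and $a_*>0$ such that, for $p\ge p_*$ and $Q$ satisfying (\ref{range}), there is $\Phi\in\cU$ with
\[
P(\Phi)=p,\qquad Q_\ell(\Phi)=Q,\qquad E(\Phi)\le I(p)+CQ^2\,\frac{\log R}R\le I(p)+\delta .
\]
\end{lem}
\begin{proof}
For $Q=0$ take $\Phi=\Psi$. Otherwise let $k=\pm Q$. Let $B$ be the disc of Lemma~\ref{ring}, and let $B'$ be the concentric disc whose radius is smaller by $s/2$. Choose a smooth function $\chi(r,x_3)\in[0,1]$, with $|\nabla\chi|\le2$, which equals $1$ on $B'$ and vanishes at distance at least one from $B'$. Let $A$ be the annulus in between. We twist $u$ inside $B'$:
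\[
\Psi_k=\big((1-\chi+\chi e^{ik\theta})\,u,\ v\big).
\]

\emph{The energy.} In the ball of $\R^3$ of radius $s/3$ about any point over $A$, we have $|v|>\tau$. The speed of $\Psi$ is at most $I(p)/p\to0$. So (\ref{sub}) gives $\Delta|u|^2\ge m^2|u|^2$ in this ball, with a fixed $m>0$. Comparison with $\sinh(m|x|)/|x|$, followed by interior estimates for the equation of $u$, yields
\[
|u|+|\nabla u|\le Ce^{-s/C}\qquad\text{on }A .
\]
Over $B'$ the twist leaves $W$ and the momentum density unchanged, and it adds $k^2|u|^2/r^2$ to $|\nabla u|^2$. Since $\int|u|^2\le CRL$ and $1\le|k|\le\sqrt R$, we obtain for large $R$
\[
E(\Psi_k)\le I(p)+Ck^2L/R,\qquad|P(\Psi_k)-p|\le R^{-10},\qquad|\nabla\Psi_k|\le2C_1 .
\]
Let $\Phi$ be the dilation of $\Psi_k$ with momentum $p$. By (\ref{dil}) and (\ref{lip}), $D\le Ck^2L/R$ along the path of dilations from $\Psi_k$ to $\Phi$. If $a_*$ is small, (\ref{range}) makes this bound at most $\delta$. So the path lies in $\cU$, and (\ref{true}) gives $Q_\ell(\Phi)=Q_\ell(\Psi_k)=\deg\Psi_k$.

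\emph{The charge.} We apply (\ref{deg}) to $\Psi_k$ with $\nu$ small. The integrand vanishes over $A$, where $|v|>\frac12$. It vanishes outside $A\cup B'$, where $\Psi_k$ is axisymmetric. Over $B'$ it equals
\[
\frac1{2\pi}\,(k\,d\theta+d\arg u)\wedge(v/|\Psi|)^*\omega=\frac k{2\pi}\,d\theta\wedge(v/|\Psi|)^*\omega .
\]
Hence $\deg\Psi_k=\pm k\deg(v,\pp B')=\pm k$, with a sign which does not depend on $k$. One of the two choices of $k$ gives charge $Q$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Let $p\ge p_*$ and let $Q$ satisfy (\ref{range}). Define
\[
I_Q(p)=\inf\{E(\Psi):\ \Psi\in\cU,\ P(\Psi)=p,\ Q_\ell(\Psi)=Q\},
\]
and let $\cS_{p,Q}$ be the set of minimizers. By Lemma~\ref{twist}, $I(p)\le I_Q(p)\le I(p)+\delta$. If $E_\infty=I_Q(p)$ and the charge is $Q$, the first alternative in Lemma~\ref{cpt} is impossible. We therefore have the following.

\begin{lem}\label{final}
If $\Psi_n\in\cU$, $Q_\ell(\Psi_n)=Q$, $P(\Psi_n)\to p$ and $E(\Psi_n)\to I_Q(p)$, then after translations a subsequence converges in $\cE$ to an element of $\cS_{p,Q}$.
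\end{lem}

In particular $\cS_{p,Q}$ is nonempty and compact up to translations. Let $\Psi\in\cS_{p,Q}$. The set $\cU\cap\{Q_\ell=Q\}$ is open, so $\Psi$ is a local minimizer of $E$ on $\{P=p\}$. By Lemmas~\ref{EL} and~\ref{reg}, it is an analytic solution of (\ref{tw}) with $c>0$ and $|\nabla\Psi|\le C_1$. As $\Psi-(0,1)$ is Lipschitz and in $L^6$, it tends to zero at infinity. By (\ref{true}), $|\Psi|\ge\rho_0$ and $\deg\Psi=Q$. This proves (i). Part (ii) now follows from Lemma~\ref{axi}.

The formula for $E(\Psi)$ in (iii) follows from Lemma~\ref{ring}. For the speed, (\ref{dil}) and Lemma~\ref{EL} give, for every fixed $t>0$,
\[
I(tp)\le E(\Psi^t)\le I(p)+\delta+(t-1)\,cp .
\]
By Lemma~\ref{ring}, $I(p)\to\infty$ and $I(tp)/I(p)\to\sqrt t$. Hence
\[
(t-1)\,\frac{cp}{I(p)}\ge\sqrt t-1+o(1).
\]
Letting $p\to\infty$, and then $t\to1$ from either side, we get $cp/I(p)\to\frac12$. Thus $c=(1+o(1))R^{-1}\log R$, uniformly in $Q$ and $\Psi$. \qed

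\section{Proofs of Theorems \ref{T2} and \ref{T3}}

We begin with Theorem~\ref{T3}. The lower bound for $|M_\ell\Psi|$ is Lemma~\ref{barrier}, and $\cS_{p,Q}\subset\cU$ by construction. The set $\cU$ is defined in terms of $E$ and $P$, so it is invariant by Lemma~\ref{cauchy}. A solution with data in $\cU$ is a continuous curve in $\cU$. Since $Q_\ell$ is locally constant on $\cU$, it is constant along this curve. This proves Theorem~\ref{T3}.

Theorem~\ref{T2} now follows by the argument of Cazenave and Lions \cite{CL}. If it were false, there would be $\varepsilon>0$, solutions $\Psi_n$ and times $t_n$ with
\[
d(\Psi_n(0),\cS_{p,Q})\to0,\qquad d(\Psi_n(t_n),\cS_{p,Q})>\varepsilon .
\]
After translations and passage to a subsequence, $\Psi_n(0)$ converges to an element of $\cS_{p,Q}$. So for large $n$ it lies in $\cU$ and has charge $Q$. By Theorem~\ref{T3} and Lemma~\ref{cauchy},
\[
\Psi_n(t_n)\in\cU,\qquad Q_\ell(\Psi_n(t_n))=Q,\qquad P(\Psi_n(t_n))\to p,\qquad E(\Psi_n(t_n))\to I_Q(p).
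\]
Both $d$ and $\cS_{p,Q}$ are invariant under translations. Lemma~\ref{final} therefore gives $d(\Psi_n(t_n),\cS_{p,Q})\to0$ along a subsequence, a contradiction. \qed

\begin{thebibliography}{99}
\small
\bibitem{Al} J. Alhelou, \emph{Mathematical and numerical analysis for a Gross--Clark--Schr\"odinger system}, Ph.D. thesis, Universit\'e Toulouse III, 2021.
\bibitem{AS} U. Al Khawaja and H. Stoof, Skyrmions in a ferromagnetic Bose--Einstein condensate, Nature 411 (2001), 918--920.
\bibitem{BCS} R. A. Battye, N. R. Cooper and P. M. Sutcliffe, Stable Skyrmions in two-component Bose--Einstein condensates, Phys. Rev. Lett. 88 (2002), 080401.
\bibitem{BGS} F. B\'ethuel, P. Gravejat and J.-C. Saut, Travelling waves for the Gross--Pitaevskii equation II, Comm. Math. Phys. 285 (2009), 567--651.
\bibitem{BOS} F. B\'ethuel, G. Orlandi and D. Smets, Vortex rings for the Gross--Pitaevskii equation, J. Eur. Math. Soc. 6 (2004), 17--94.
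\bibitem{BN} H. Brezis and L. Nirenberg, Degree theory and BMO, Part I, Selecta Math. 1 (1995), 197--263.
\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CL} T. Cazenave and P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Comm. Math. Phys. 85 (1982), 549--561.
\bibitem{CM} D. Chiron and M. Mari\c{s}, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, Arch. Ration. Mech. Anal. 226 (2017), 143--242; arXiv:1203.1912.
\bibitem{G} P. G\'erard, The Gross--Pitaevskii equation in the energy space, Contemp. Math. 473 (2008), 129--148.
\bibitem{GM} \emph{Global minimizers of the Ginzburg--Landau equation}, preprint, arXiv:2612.24720.
\bibitem{H} D. S. Hall, M. R. Matthews, J. R. Ensher, C. E. Wieman and E. A. Cornell, Dynamics of component separation in a binary mixture of Bose--Einstein condensates, Phys. Rev. Lett. 81 (1998), 1539--1542.
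\bibitem{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin, Stable defects of minimizers of constrained variational principles, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988), 297--322.
\bibitem{J} R. L. Jerrard, Lower bounds for generalized Ginzburg--Landau functionals, SIAM J. Math. Anal. 30 (1999), 721--746.
\bibitem{KS} T. Kaneda and H. Saito, Collision dynamics of Skyrmions in a two-component Bose--Einstein condensate, arXiv:1601.01773.
\bibitem{KMM} M. Kowalczyk, J. Mederski and I. Miranda, Global well-posedness and orbital stability of the Gross--Pitaevskii branch in a coupled defocusing Schr\"odinger system, arXiv:2610.24261.
\bibitem{LW} T.-C. Lin and J. Wei, Half-skyrmions and spike-vortex solutions of two-component nonlinear Schr\"odinger systems, J. Math. Phys. 48 (2007), 053518.
\bibitem{Lo} O. Lopes, Radial symmetry of minimizers for some translation and rotation invariant functionals, J. Differential Equations 124 (1996), 378--388.
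\bibitem{LM} S. L\'opez-Mart\'inez, Momentum-mass normalized dark-bright solitons to one dimensional Gross--Pitaevskii systems, arXiv:2508.19216.
\bibitem{Ma1} M. Mari\c{s}, On the symmetry of minimizers, Arch. Ration. Mech. Anal. 192 (2009), 311--330.
\bibitem{Ma2} M. Mari\c{s}, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, Ann. of Math. 178 (2013), 107--182.
\bibitem{Mi} P. Mironescu, Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale, C. R. Acad. Sci. Paris S\'er. I 323 (1996), 593--598.
\bibitem{RV} E. Radu and M. S. Volkov, Stationary ring solitons in field theory: knots and vortons, Phys. Rep. 468 (2008), 101--151.
\bibitem{RS} J. Rubinstein and P. Sternberg, Homotopy classification of minimizers of the Ginzburg--Landau energy and the existence of permanent currents, Comm. Math. Phys. 179 (1996), 257--263.
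\bibitem{RA} J. Ruostekoski and J. R. Anglin, Creating vortex rings and three-dimensional skyrmions in Bose--Einstein condensates, Phys. Rev. Lett. 86 (2001), 3934--3937.
\bibitem{Sa1} E. Sandier, Locally minimising solutions of $-\Delta u=u(1-|u|^2)$ in $\R^2$, Proc. Roy. Soc. Edinburgh Sect. A 128 (1998), 349--358.
\bibitem{Sa2} E. Sandier, Lower bounds for the energy of unit vector fields and applications, J. Funct. Anal. 152 (1998), 379--403.
\bibitem{SS} E. Sandier and S. Serfaty, \emph{Vortices in the Magnetic Ginzburg--Landau Model}, Birkh\"auser, 2007.
\bibitem{SR} C. M. Savage and J. Ruostekoski, Energetically stable particlelike skyrmions in a trapped Bose--Einstein condensate, Phys. Rev. Lett. 91 (2003), 010403.
\bibitem{Sh} I. Shafrir, Remarks on solutions of $-\Delta u=(1-|u|^2)u$ in $\R^2$, C. R. Acad. Sci. Paris S\'er. I 318 (1994), 327--331.
\bibitem{W} E. Witten, Superconducting strings, Nuclear Phys. B 249 (1985), 557--592.
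\bibitem{WAS} S. W\"uster, T. E. Argue and C. M. Savage, Numerical study of the stability of skyrmions in Bose--Einstein condensates, Phys. Rev. A 72 (2005), 043616.
\end{thebibliography}

\end{document}
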